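\documentclass[a4paper,10pt,leqno]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}

\title{Local smoothing for waves in planar domains: failure of the Euclidean estimate and sharp exponent on the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sogge's local smoothing conjecture is a theorem in the plane and on closed surfaces. We show that its analogue for the Dirichlet wave equation is false in every smooth bounded planar domain, for $7/2<p<14/3$. For the disk we determine the optimal loss of derivatives for all $p\geq4$: it is $\max(\frac27-\frac1p,\frac12-\frac2p)$. The extra loss is carried by waves of frequency $\lambda$ at distance $\lambda^{-4/7}$ from the boundary. The upper bound uses the joint eigenbasis of the Laplacian and the rotations, and the convexity of the phases of Bessel functions, to move the problem to a torus. The lower bound rests on a count of zero sum quadruplets of Airy zeros, which form a slightly convex sequence.
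\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, let $\Delta$ be its Dirichlet Laplacian, and put $P=\sqrt{-\Delta}$. For $2\leq p\leq\infty$, let $\sigma_\Omega(p)$ be the infimum of the $\mu$ such that, for all $T>0$ and $\beta\in C_c^\infty(0,\infty)$,
\begin{equation}\label{LS}
\|e^{itP}\beta(P/\lambda)f\|_{L^p([0,T]\times\Omega)}\lesssim_{T,\beta}\lambda^\mu\|f\|_{L^p(\Omega)},\qquad\lambda\geq1.
\end{equation}
This is the number of derivatives that a wave loses in $L^p$ after averaging in time.

Without a boundary, Sogge \cite{So91} conjectured that the loss is $\frac12-\frac2p$ for $p\geq4$, and therefore $0$ for $2\leq p\leq4$. This was proved in the plane by Guth, Wang and Zhang \cite{GWZ}, and on closed surfaces by Gao, Liu, Miao and Xi \cite{GLMX}. We ask whether it remains true with a boundary, where rays may be reflected arbitrarily many times in a unit of time. The answer is negative in every domain, and on the disk we find the correct exponent in the whole range $p\geq4$.

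\subsection{Main result}

Let $\D$ be the unit disk.

\begin{theorem}\label{main}
For $4\leq p\leq\infty$,
\[\sigma_\D(p)=\max\Big(\frac27-\frac1p,\ \frac12-\frac2p\Big).\]
\end{theorem}

We make a few comments.
\begin{itemize}
\item In this range, the Euclidean exponent is correct exactly when $p\geq14/3$. At $p=4$ the loss is $1/28$ instead of $0$.
\item The loss is not a consequence of the billiard dynamics alone. It comes from the third term in \eqref{airy} below, which is a correction to the Bohr--Sommerfeld rule.
\item For $2<p<4$, interpolation with $p=2$ gives $\sigma_\D(p)\leq\frac17(\frac12-\frac1p)$. This does not meet our lower bound, and we leave that range open. We also do not decide whether \eqref{LS} holds at $\mu=\sigma_\D(p)$.
\end{itemize}

The case $p=\infty$, duality and interpolation give the Euclidean fixed time bound, up to $\eps$.

\begin{corollary}
On the disk, $\|e^{itP}\beta(P/\lambda)\|_{L^p\to L^p}\lesssim_{T,\eps}\lambda^{|1/2-1/p|+\eps}$ for $|t|\leq T$ and $1\leq p\leq\infty$.
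\end{corollary}

In the plane, the operator $J_0(tP)$ is the mean over circles of radius $t$. On the disk it satisfies the local form of Bourgain's circular maximal theorem.

\begin{corollary}
For $2<p<\infty$, $\ \|\sup_{1\leq t\leq2}|J_0(tP)f|\|_{L^p(\D)}\lesssim\|f\|_{L^p(\D)}$.
\end{corollary}

Indeed, by the asymptotics of $J_0$ and Sobolev's inequality in $t$, the frequency $\lambda$ contributes $O(\lambda^{-1/2+1/p+\sigma_\D(p)+\eps})$. The exponent is negative for small $\eps$.

\subsection{Extension of the lower bound to all planar domains}

The lower bound needs only one point of positive curvature on the boundary, and a bounded domain always has one.

\begin{theorem}\label{lower}
For every smooth bounded domain $\Omega\subset\R^2$ and $2\leq p\leq\infty$,
\[\sigma_\Omega(p)\geq\max\Big(0,\ \frac27-\frac1p,\ \frac12-\frac2p\Big).\]
In particular the Euclidean estimate fails in $\Omega$ for $7/2<p<14/3$, however small $T$ is.
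\end{theorem}

\subsection{Background}

Without a boundary, the fixed time loss $\frac12-\frac1p$ is due to Peral and Miyachi, and to Seeger, Sogge and Stein \cite{SSS} on manifolds. A gain from averaging in time was found in \cite{So91,MSS}. The sharp gain was obtained for large $p$ by Wolff \cite{Wo}, for $p\geq6$ by decoupling \cite{BD,BHS}, and finally for $p\geq4$ in \cite{GWZ,GLMX}. A recent preprint \cite{OA} treats $\R^3$.

With a boundary, Smith and Sogge \cite{SS94} proved fixed time $L^p$ bounds outside a convex obstacle. Inside a domain, the sharp results known to us concern $L^2$ or $L^1$ data. They include the spectral cluster bounds of \cite{SS07} and the dispersive bounds of Ivanovici, Lebeau and Planchon \cite{ILP14}. Ivanovici \cite{Iv} showed that gliding rays destroy some of the Euclidean Strichartz estimates. We know of no earlier determination of $\sigma_\Omega(p)$ for any $p>2$ in a smooth bounded planar domain.

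The works \cite{ILP14,ILP21} on the Friedlander model are the closest to ours. They decompose waves according to the distance to the boundary, and pass between gallery modes and reflected waves by Poisson summation. The lower order term in the Airy phase already appears in their analysis of waves reflected many times. In our problem, the dispersion created by this term is the source of the loss.

Our starting point is Chabert's work \cite{Ch} on $L^2\to L^4$ bounds for thin spectral projectors on the disk. It expands in joint eigenfunctions and exploits two convexity properties of their phase, one for the radial frequency and one for the phase at the boundary. It also counts resonant quadruplets by combining an integrality constraint with a second difference of a convex function. We use the two convexities as curvature conditions in Section \ref{secphases}, and the counting argument in Lemma \ref{count}. No statement of \cite{Ch} is needed.

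\subsection{Outline of the proof}

In Section \ref{secnot} we split the spectrum of the disk into layers. A wave in a given layer has about $K$ radial oscillations and is reflected about $M$ times in a unit of time.

In Section \ref{secred} we compare such a wave with the function on $\T^2$ that has the same coefficients. The comparison is made in a thin annulus just outside the disk, where there is no caustic. It costs only $\lambda^\eps$ in $L^4$, because local smoothing estimates can be composed: the time average produced by one of them supplies the initial datum for the next.

On the torus, the joint spectrum lies on a cone, but above a slightly distorted lattice. In Section \ref{secmain} we show that the distortion costs at most $\min(K,1+M/K)^{1/4}$ in $L^4$. This is largest when $M=K^2$, and there we construct a wave that realizes it. Section \ref{seckernel} contains the bounds for $p=\infty$.

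\section{Notations and first reductions}\label{secnot}

Fix $T$, a small $\eps>0$, and $\beta$, which we may assume supported in $[\frac12,2]$. Let $\lambda$ be large and $L=\lambda^\eps$. We write $A\lessapprox B$ for $A\leq CL^{C_0}B$, where $C_0$ is absolute. A term is \emph{negligible} if it is $O(\lambda^{-N})$ for all $N$, multiplied by $\|f\|_4$ when it depends on $f$.

The joint eigenfunctions of $P$ and $D_\theta=-i\partial_\theta$ on $\D$ are $J_n(\rho r)e^{in\theta}$, where $n\in\Z$, $\rho>0$, $J_n(\rho)=0$, and
\begin{equation}\label{Jn}
J_n(x)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{i(n\alpha-x\sin\alpha)}d\alpha.
\end{equation}
Put $\nu=n/\rho$. By the symmetry $\theta\mapsto-\theta$ and a smooth partition of unity, we reduce to multipliers $\psi(P,D_\theta)$ with $\psi(\rho,n)$ supported in
\[\lambda/2\leq\rho\leq2\lambda,\qquad a/2\leq1-\nu\leq\min(2a,5/4),\]
where $a\leq1$ is dyadic. We set
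\[M=a^{-1/2},\qquad K=\lambda a^{3/2},\qquad Q=\lambda a^{1/2},\qquad\text{so that}\quad\lambda=KM^3.\]
The zeros of $J_n$ satisfy $\rho-|n|\gtrsim\rho^{1/3}$. Hence only $O(\log\lambda)$ values of $a$ occur, and $K\gtrsim1$ for each of them.

Let $\Pi$ be the set of real $(\rho,n)$ with $\lambda/8\leq\rho\leq8\lambda$ and $a/8\leq1-\nu\leq\min(8a,3/2)$. A \emph{symbol} is a function on $\Pi$ whose derivatives of all orders in the variables $\rho/\lambda$ and $(1-\nu)/a$ are bounded uniformly in $\lambda,a$. Thus $\psi$ is a symbol. We fix a second compactly supported symbol $\psi_1$, equal to $1$ near the support of $\psi$.

A compactly supported symbol defines a Fourier multiplier in $(t,\theta)\in\R\times\T$. Its kernel is bounded in $L^1$ and decays rapidly for $|t|\gg1/(\lambda a)$. Note that $1/(\lambda a)\lesssim1/M$.

The phase of the Bessel functions is
\[S_r(\rho,n)=\rho\,\phi_r(\nu),\qquad\phi_r(\nu)=\sqrt{r^2-\nu^2}-\nu\arccos(\nu/r).\]
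Define $\Lambda(n,\kappa)$, homogeneous of degree one, by $S_1(\Lambda,n)=\pi\kappa$. Let $-\omega_k$ be the $k$th zero of the Airy function. By \cite[(9.9.6), (9.9.18)]{DLMF},
\begin{equation}\label{airy}
\kappa_k:=\frac2{3\pi}\omega_k^{3/2}=k-\frac14+\frac5{72\pi^2(k-\frac14)}+O(k^{-3}).
\end{equation}
Let $H_n=J_n+iY_n$ be the Hankel function. The following facts are proved in Appendix \ref{appB}.

\begin{lemma}\label{bessel}
The following hold on $\Pi$.

i. For $1\leq r\leq1+a$ we have $H_n(\rho r)=Q^{-1/2}h_re^{iS_r}$, where $h_r$ and $a\partial_rh_r$ are symbols, uniformly in $r$.

ii. There is a real function $\Theta=S_1/\pi+g$ such that $\partial_\rho\Theta\simeq1/M$ and all derivatives of $g$ of positive order in the symbol variables are $O(K^{-1/2})$. For $n\in\Z$, the zeros of $J_n$ are the points $\lambda_{n,k}$ where $\Theta$ equals an integer $k$. They satisfy $k\simeq K$ and
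\begin{equation}\label{zeros}
\int_0^1J_n(\lambda_{n,k}r)^2r\,dr=\frac{\partial_\rho\Theta(\lambda_{n,k},n)}{\lambda_{n,k}},\qquad\lambda_{n,k}=\Lambda(n,\kappa_k)+O(\lambda^{-1/2}).
\end{equation}

iii. For $n\in\Z$ and $0\leq r\leq1+a$ we have $|\partial_\rho^lJ_n(\rho r)|\lesssim_lM^{-l}$. If $M\geq L$, then $J_n(\rho r)$ is negligible for $r\leq1-La$, and a smooth cutoff to $|\alpha|\leq2L/M$ can be inserted in \eqref{Jn}, at $x=\rho r$, with a negligible error.
\end{lemma}

We can now state the bounds to be proved in each layer.

\begin{proposition}\label{layers}
Let $A_p$ be the norm of $f\mapsto e^{itP}\psi(P,D_\theta)f$ from $L^p(\D)$ to $L^p([0,T]\times\D)$, and let $m=\min(K,1+M/K)$. Then

i. $A_4^4\lessapprox m$;

ii. $A_\infty^2\lessapprox K^2M$;

iii. $A_\infty^2\lessapprox\lambda$ if $K\geq M^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{layers} and Theorem \ref{lower}]
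If $K\leq M^2$ then $K^2M\leq\lambda$, so $A_\infty^2\lessapprox\lambda$ in every layer. If $M\leq K$ then $m\leq2$. If $K\leq M$ then
\[m\lesssim(M/K)^{3/7}K^{4/7}=\lambda^{1/7},\qquad m^3K^2M\lesssim(M/K)^2K\cdot K^2M=\lambda.\]
In both cases $A_4\lessapprox\lambda^{1/28}$ and, by interpolation, $A_{14/3}^{14}\leq A_4^{12}A_\infty^2\lessapprox\lambda$. Summing over the layers gives the exponents $\frac1{28},\frac1{14},\frac12$ at $p=4,\frac{14}3,\infty$. A second interpolation gives the upper bound for all $p\geq4$. The lower bound is Theorem \ref{lower}.
\end{proof}

\section{Reduction to a problem on the torus}\label{secred}

\subsection{Three curved phases}\label{secphases}

We use two boundaryless results. Let $P_0=\sqrt{-\Delta_{\R^2}}$. The first is the theorem of \cite{GWZ}, which after scaling reads
\begin{equation}\label{GWZ}
\|e^{itP_0}\beta(P_0/\lambda)f\|_{L^4([-\tau,\tau]\times\R^2)}\lesssim_{\eps,\beta}\tau^{1/4}(\lambda\tau)^\eps\|f\|_4,\qquad\lambda\tau\geq1.
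\end{equation}
The second is the theorem of \cite{GLMX}, in the following uniform form. The uniformity is proved in Appendix \ref{appU}.

\begin{lemma}\label{unif}
Fix a compact interval $I$, a function $\chi_1\in C_c^\infty(0,\infty)$, and positive constants $c,C_l$. Let $\chi_2$ range over a bounded subset of $C_c^\infty(\R)$. Let $\Phi(\tau,z)$ be real on $I\times J$, where the interval $J$ contains the $c$-neighborhood of the support of $\chi_2$, with $\|\Phi\|_{C^l}\leq C_l$ for all $l$ and $|\partial_\tau\partial_z^2\Phi|\geq c$. Put
\[\mathcal M_\tau(\xi)=e^{i\xi_1\Phi(\tau,\xi_2/\xi_1)}\chi_1(\xi_1/R)\chi_2(\xi_2/\xi_1).\]
Then, uniformly in $\Phi$, $\chi_2$ and $R>0$,
\[\|\mathcal M_\tau(D)G\|_{L^4(I\times\R^2)}\lesssim_\eps(1+R)^\eps\|G\|_{L^4(\R^2)}.\]
\end{lemma}

The conclusion is invariant under linear changes of the variable $\xi$. By de Leeuw's transference \cite{dL}, it also holds on $\R\times\T$. It holds as well for trigonometric polynomials with arbitrary real frequencies, if integrals over $\R^2$ are replaced by mean values. In both cases one multiplies $G$ by a slowly varying cutoff and passes to the limit.

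The two convexity properties of \cite{Ch} are
\[\partial_\nu^2\phi_1=(1-\nu^2)^{-1/2},\qquad\partial_r\partial_\nu^2\phi_r=-r(r^2-\nu^2)^{-3/2}.\]
They show that the lemma applies on $\Pi$, uniformly in $a$, to the following phases.

\smallskip
(P1) $S_r-2yS_1$, for fixed $y\in[0,1]$. Here $\tau=(r-1)/a\in[0,1]$, $\xi=(a^{3/2}\rho,a^{1/2}(\rho-n))$ and $R=K$.

(P2) $S_r+2yS_1$, for fixed $r\in[1,1+a]$. Here $\tau=y/L\in[-2,2]$, $\xi=L(a^{3/2}\rho,a^{1/2}(\rho-n))$ and $R=LK$.

(P3)\footnote{This phase is a function of $(n,\kappa)$, for $(\Lambda(n,\kappa),n)\in\Pi$.} $t(\Lambda(n,\kappa)-n)$. Here $\tau=t/L\in[-3,3]$, $\xi=L(M\kappa,M^{-2}n)$ and $R=LKM$.
\smallskip

For (P1) and (P2) we have $z=(1-\nu)/a$. Since $r-\nu\simeq a$ and $r+\nu\simeq1$, the function $a^{-3/2}\phi_r(1-az)$ is bounded in $C^\infty$ in the variables $((r-1)/a,z)$. The two identities above give the curvature condition.

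For (P3), write the phase as $\tau\xi_1\Phi_0(z)$ and put $n=\Lambda\cos\gamma$, so that $M\gamma\simeq1$. Since $\partial_\rho S_1=\sin\gamma$ and $\partial_nS_1=-\gamma$, we find
\[z=\frac{\pi\cos\gamma}{M^3(\sin\gamma-\gamma\cos\gamma)},\qquad\Phi_0'(z)=M^2\Big(\frac\gamma{\sin\gamma}-1\Big).\]
Both are bounded in $C^\infty$ as functions of $M\gamma$, and both have a first derivative of size $\simeq1$. Hence $|\Phi_0''|\simeq1$.

\subsection{Free waves}

Let $\D_a=\{r\leq1+a\}$. For $f$ supported in $\D_a$, put
\[B(\rho,n)=\frac{\rho\,\psi(\rho,n)}{2\pi}\int f\,J_n(\rho r)e^{-in\theta}dx.\]
By Hankel inversion, the corresponding wave in $\R^2$ is
\[U_\psi(t)f:=e^{itP_0}\psi(P_0,D_\theta)f=\sum_n\int e^{i(t\rho+n\theta)}J_n(\rho r)B(\rho,n)\,d\rho.\]

\begin{lemma}\label{free}
For $M|t|\geq1$, the kernel of $U_\psi(t)$ on $\D_a\times\D_a$ is $O(\lambda^3(M|t|)^{-N})$ for every $N$. Moreover, for $f$ supported in $\D_a$,
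\[\|(1+M|t|)U_\psi(t)f\|_{L^4(\R\times\D_a)}\lessapprox M^{-1/4}\|f\|_4.\]
The same holds with $\psi_1$ in place of $\psi$.
\end{lemma}

\begin{proof}
The kernel bound follows by integrating by parts in $\rho$, using Lemma \ref{bessel}.iii and $\lambda a\gtrsim M$. So the times $|t|\geq L/M$ are negligible.

For the other times, take $\beta_1\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac18,8]$. For each fixed $r$,
\[U_\psi(t)f=\psi(D_t,D_\theta)\big[e^{itP_0}\beta_1(P_0/\lambda)f\big].\]
The kernel of $\psi(D_t,D_\theta)$ is bounded in $L^1$ and negligible for $|t|\geq L/M$. We conclude by \eqref{GWZ} with $\tau=2L/M$.
\end{proof}

\subsection{From the disk to the torus and back}

Let $f\in L^4(\D)$, extended by zero. By \eqref{zeros}, the Dirichlet wave $u=e^{itP}\psi(P,D_\theta)f$ is
\[u=\sum_{n,k}c_{n,k}e^{i(t\lambda_{n,k}+n\theta)}J_n(\lambda_{n,k}r),\qquad c_{n,k}=\frac B{\partial_\rho\Theta}(\lambda_{n,k},n).\]
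We compare it with
\[\tilde u(t,\theta,y)=\sum_{n,k}c_{n,k}e^{i(t\lambda_{n,k}+n\theta+2\pi ky)},\qquad(\theta,y)\in\T^2:=\T\times\R/\Z.\]

\begin{proposition}\label{transplant}
There is $t_0\in[0,1]$ such that $\|\tilde u(t_0)\|_{L^4(\T^2)}\lessapprox\lambda^{1/2}\|f\|_4$. Moreover, up to a negligible term,
\[\|u\|_{L^4([0,T]\times\D)}\lessapprox\lambda^{-1/2}\|\tilde u\|_{L^4([-2L,2L]\times\T^2)}.\]
\end{proposition}

\begin{proof}
Both bounds rest on a reproducing identity. Take $\chi_a\in C_c^\infty(1,1+a)$ of integral one, with $|\chi_a^{(l)}|\lesssim a^{-1-l}$. Multiply the Wronskian relation
\[r\big(J_n(\rho r)\partial_rH_n(\rho r)-H_n(\rho r)\partial_rJ_n(\rho r)\big)=2i/\pi\]
by $\chi_a$, and integrate by parts in the second term. Since $|\partial_rS_r|\simeq Q$ and $1/a\lesssim Q$, Lemma \ref{bessel}.i gives
\begin{equation}\label{repro}
1=\int_1^{1+a}J_n(\rho r)\mathcal R_r(\rho,n)\,r\,dr,\qquad\mathcal R_r=a^{-1}Q^{1/2}\tilde h_re^{iS_r},
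\end{equation}
where the $\tilde h_r$ are symbols, uniformly in $r$.

\emph{First bound.} Poisson summation in the variable $\Theta$ gives
\begin{equation}\label{poisson}
\sum_k\frac{\delta(\rho-\lambda_{n,k})}{\partial_\rho\Theta}=\sum_{j\in\Z}e^{2\pi ij\Theta}.
\end{equation}
Therefore $\tilde u(t,\theta,y)=\sum_jV(t,\theta,y+j)$, where
\[V(t,\theta,y)=\sum_n\int e^{i(t\rho+n\theta+2\pi y\Theta)}B\,d\rho.\]
Let $v_r(t,\theta)$ be the restriction of $U_\psi(t)f$ to the radius $r$. Its Fourier transform is $J_n(\rho r)B$. So \eqref{repro} gives
\[V(\cdot,\cdot,y)=\int_1^{1+a}\big[\psi_1e^{2\pi iy\Theta}\mathcal R_r\big](D_t,D_\theta)\,v_r\,r\,dr.\]
For $|y|\leq2L$, the multiplier $\psi_1e^{2\pi iyg}\tilde h_r$ has a kernel of $L^1$ norm $\lessapprox1$. We apply Lemma \ref{unif} with (P2) for each $r$, then H\"older's inequality in $r$, then Lemma \ref{free}:
\[\|V\|_{L^4(\R\times\T\times[-2L,2L])}\lessapprox a^{-1}Q^{1/2}\int_1^{1+a}\|v_r\|_4\,dr\lessapprox a^{-1/4}Q^{1/2}M^{-1/4}\|f\|_4=\lambda^{1/2}M^{-1/4}\|f\|_4.\]

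Now let $0\leq t\leq1/M$ and $|y|\geq L$. Then $|\partial_\rho(t\rho+2\pi y\Theta)|\simeq|y|/M$. Each $\rho$ derivative of $B$ or of $\partial_\rho\Theta$ costs at most $1/M$. Hence $V=O(\lambda^C|y|^{-N})\|f\|_4$ there. Only $O(L)$ values of $j$ matter for these times, and so
\[\int_0^{1/M}\|\tilde u(t)\|_{L^4(\T^2)}^4dt\lessapprox\lambda^2M^{-1}\|f\|_4^4.\]
This gives $t_0$.

\emph{Second bound.} Define a source in the annulus $1\leq r\leq1+a$ by
\[F(t,r,\theta)=\sum_{n,k}c_{n,k}\frac{\mathcal R_r(\lambda_{n,k},n)}{2\pi\lambda_{n,k}}e^{i(t\lambda_{n,k}+n\theta)}.\]
Checking each term with \eqref{repro}, we get
\[u(t)=\int_\R U_{\psi_1}(t-t')F(t')\,dt'\qquad\text{on }\D.\]
By Lemma \ref{free}, the part $|t'|\geq L$ is negligible for $0\leq t\leq T$. On the rest, apply H\"older's inequality in $t'$ with the weight $1+M|t-t'|$, using $\int(1+M|t|)^{-4/3}dt\simeq M^{-1}$. With Lemma \ref{free} this gives, up to a negligible term,
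\[\|u\|_{L^4([0,T]\times\D)}\lessapprox M^{-1}\|F\|_{L^4(|t|\leq L)}.\]

For every $y\in[0,1]$ we have
\[F(\cdot,r,\cdot)=\Big[\psi_1\frac{\mathcal R_r}{2\pi\rho}e^{-2\pi iy\Theta}\Big](D_t,D_\theta)\,\tilde u(\cdot,\cdot,y).\]
The multiplier equals $MQ^{-1/2}e^{i(S_r-2yS_1)}$ times a compactly supported symbol. Its kernel is negligible and rapidly decreasing for $|t|\geq L$, so we may restrict $\tilde u$ to $|t|\leq2L$. Lemma \ref{unif} with (P1) then gives, up to a negligible term,
\[\|F\|_{L^4(|t|\leq L)}\lessapprox MQ^{-1/2}a^{1/4}\|\tilde u(\cdot,\cdot,y)\|_{L^4([-2L,2L]\times\T)}.\]
Take the fourth power and integrate in $y$. As $Q^{-1/2}a^{1/4}=\lambda^{-1/2}$, the proof is complete.
\end{proof}

\section{Analysis of the leading term: convexity and spacing of the Airy zeros}\label{secmain}

\subsection{The upper bound on the torus}

Together with Proposition \ref{transplant}, the next statement proves Proposition \ref{layers}.i.

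\begin{proposition}\label{torus}
For $t_0\in[0,1]$, $\ \|\tilde u\|_{L^4([-2L,2L]\times\T^2)}\lessapprox m^{1/4}\|\tilde u(t_0)\|_{L^4(\T^2)}$.
\end{proposition}

\begin{proof}
After a translation in time we may take $t_0=0$ and work on $|t|\leq3L$. Put $G=\tilde u(0)$. By \eqref{zeros}, replacing $\lambda_{n,k}$ by $\Lambda(n,\kappa_k)$ changes $\tilde u(t)$ by $O(L\lambda^{-1/2}\|G\|_2)$ in $L^2(\T^2)$. There are $O(\lambda^2)$ frequencies, so the change is $O(L\|G\|_2)$ in $L^4(\T^2)$. We therefore make this replacement, and write
\[G=\sum_kG_k(\theta)e^{2\pi iky},\qquad\tilde u=\sum_ku_k(t,\theta)e^{2\pi iky},\qquad u_k=e^{it\Lambda(D_\theta,\kappa_k)}G_k.\]
The factor $e^{itn}$ omitted in (P3) is only a translation in $\theta$.

\emph{The bound $K^{1/4}$.} Choose numbers $\kappa_k'$ close to $\kappa_k$ and linearly independent over $\mathbb Q$. The mean over $y\in\R$ of $|\sum b_ke^{i\kappa_k'y}|^4$ is then $2(\sum|b_k|^2)^2-\sum|b_k|^4$. Apply Lemma \ref{unif} with (P3), in its mean value form, to $\sum G_k(\theta)e^{i\kappa_k'y}$, and let $\kappa_k'\to\kappa_k$. We obtain
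\[\Big\|\Big(\sum|u_k|^2\Big)^{1/2}\Big\|_{L^4_{t,\theta}}\lessapprox\Big\|\Big(\sum|G_k|^2\Big)^{1/2}\Big\|_{L^4_\theta}\lesssim\|G\|_4.\]
There are $O(K)$ values of $k$. Bernstein's inequality in $y$ gives $\|\tilde u\|_4\lessapprox K^{1/4}\|G\|_4$. This suffices when $M\geq K^2$.

\emph{The bound $(1+M/K)^{1/4}$, for $M\leq K^2$.} Cut the range of $k$ into $N_0\simeq(1+M/K)^{1/2}$ intervals $I$ of length $\lesssim K/N_0$. By \eqref{airy}, $\kappa_k$ differs by $O(K^{-3})$ from a function whose second derivative is $O(K^{-3})$. Hence on $I$ we have $\kappa_k=l_I(k)+d_k$, where $l_I$ is affine, and the supremum and the total variation of $d_k$ on $I$ are
\[O\big((K/N_0)^2K^{-3}+K^{-2}\big)=O(1/M).\]
Let $G_I$ and $\tilde u_I$ be the parts of $G$ and $\tilde u$ with $k\in I$. The frequencies $(n,l_I(k))$ lie on a translate of a lattice. So (P3) and transference give
\[\|e^{it\Lambda(n,l_I(k))}G_I\|_{L^4([-3L,3L]\times\T^2)}\lessapprox\|G_I\|_4,\]
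where $(n,k)$ stands for the frequency on $\T^2$.

It remains to apply the multiplier $\exp\big(it[\Lambda(n,l_I(k)+d_k)-\Lambda(n,l_I(k))]\big)$. Since $\partial_\kappa\Lambda=\pi/\sin\gamma\simeq M$, this is a smooth function of the three bounded quantities $n/\lambda$, $l_I(k)/K$ and $Md_k$, with $C^5$ norm $\lessapprox1$. By Fourier inversion it is a superposition of translations composed with multipliers $e^{i\tau Md_k}$. The latter have total variation $O(|\tau|)$, hence norm $O(1+|\tau|)$ on $L^4$ by the theorem of M.~Riesz. Thus $\|\tilde u_I\|_4\lessapprox\|G_I\|_4$.

Finally we use the standard inequalities
\[\Big\|\sum_I\tilde u_I\Big\|_4\lesssim N_0^{1/2}\Big(\sum_I\|\tilde u_I\|_4^4\Big)^{1/4},\qquad\sum_I\|G_I\|_4^4\lesssim\|G\|_4^4.\]
They follow by interpolating between $L^2$ and $L^\infty$ with smooth cutoffs, and from the theorem of M.~Riesz. Since $N_0^{1/2}\simeq(1+M/K)^{1/4}$, we are done.
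\end{proof}

\subsection{Counting zero sum quadruplets}

The next lemma says that, at the critical scale $M=K^2$, the convexity in \eqref{airy} is enough to put the modes out of phase with each other. The argument follows the quadrilateral Jarn\'ik lemma of \cite{Ch}.

\begin{lemma}\label{count}
Let $K$ be a large integer, $|\Xi|\simeq K^2$, and let $I$ be a fixed bounded interval. Then
\[\int_I\Big|\sum_{K\leq k<2K}b_ke^{i\ell\,\Xi\kappa_k}\Big|^4d\ell\lesssim K\log K\sum_k|b_k|^4.\]
\end{lemma}

\begin{proof}
Majorize $1_I$ by a nonnegative Schwartz function with compactly supported Fourier transform, and expand. Only quadruplets with
\[|\kappa_{k_1}-\kappa_{k_2}-\kappa_{k_3}+\kappa_{k_4}|\lesssim K^{-2}\]
remain. By \eqref{airy}, the integer $k_1-k_2-k_3+k_4$ is then $O(1/K)$, so it vanishes. Write the quadruplet as $(k,k+s,k+s',k+s+s')$. By \eqref{airy} again,
\[\kappa_{k_1}-\kappa_{k_2}-\kappa_{k_3}+\kappa_{k_4}=\frac5{36\pi^2}\int_0^s\!\!\int_0^{s'}\frac{d\tau\,d\tau'}{(k-\frac14+\tau+\tau')^3}+O(K^{-3}).\]
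The integral has size $|ss'|K^{-3}$, so $|ss'|\lesssim K$. There are $O(K\log K)$ such pairs with $|s|,|s'|\leq K$. By H\"older's inequality in $k$, each contributes $O(\sum|b_k|^4)$.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

The bound $\sigma_\Omega(p)\geq\max(0,\frac12-\frac2p)$ is the Euclidean one \cite{So91}. The examples that prove it live in an arbitrarily small ball for a short time, so they apply in $\Omega$ by finite speed of propagation. We prove $\sigma_\Omega(p)\geq\frac27-\frac1p$.

Let $K$ be a large integer, and take $\lambda=K^7$ and $a=K^{-4}$, so that $M=K^2$. A small $\delta>0$ will be fixed at the end. The constants $c,c_0,C$ do not depend on $\delta$ or $K$. The constants in $\lesssim$, $O$ and $o$ may depend on $\delta$.

\emph{Step 1: a model wave.} The functions $e_k(X)=\mathrm{Ai}(X-\omega_k)/\mathrm{Ai}'(-\omega_k)$ are orthonormal in $L^2(0,\infty)$. They satisfy $-e_k''+Xe_k=\omega_ke_k$, $e_k(0)=0$ and $e_k'(0)=1$. Fix a nonnegative $\chi_0\in C_c^\infty(0,1)$ with $2\pi\int\chi_0^2=1$, and let $\chi(\tau)=\delta^{-1/2}\chi_0((\tau-1)/\delta)$. For $Y\in\R$ and $X\geq0$, put $W=\sum_{K\leq k<2K}W_k$, where
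\[W_k(\ell,Y,X)=(\lambda K)^{-1/2}\int e^{i(\eta Y-\ell\omega_k\eta^{1/3})}\eta^{1/3}e_k(\eta^{2/3}X)\chi(\eta/\lambda)\,d\eta.\]
Then $\|W(\ell)\|_2=1$, $W$ vanishes at $X=0$, and
\begin{equation}\label{model}
(\partial_Y\partial_\ell+\partial_X^2+X\partial_Y^2)W=0.
\end{equation}
Since $\omega_k\simeq K^{2/3}$, every $G$ in the span of these $e_k$ satisfies $\|X^i\partial_X^jG\|_2\lesssim K^{(2i+j)/3}\|G\|_2$. For $j\leq1$ this follows from the energy identity and the exponential decay for $X\geq2\omega_{2K}$. For larger $j$ it follows from the equation. Using Plancherel's theorem, with $Y$ acting as $i\partial_\eta$, we get for bounded $\ell$
\begin{equation}\label{weights}
\|Y^{i_1}X^{i_2}\partial_Y^{i_3}\partial_X^{i_4}\partial_\ell^{i_5}W\|_2\lesssim K^{-4i_1-4i_2+7i_3+5i_4+3i_5}.
\end{equation}

\emph{Step 2: an approximate solution in $\Omega$.} We use the classical whispering gallery ansatz, see \cite{BB}. Take boundary normal coordinates $(s,x)$ centered at a point of positive curvature. The metric is $dx^2+(1-\frac12b(s)^3x)^2ds^2$, with $b>0$. Choose $T_0\leq T/2$ small, and a cutoff $\zeta$ supported in the chart and equal to $1$ near $\{|s|\leq2T_0,\ x=0\}$. For $|t|\leq T_0$, set
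\[w=\zeta\,b(t)^{1/2}W(\ell(t),Y,X),\qquad Y=s-t+\gamma(t)x^2,\quad X=b(t)x,\]
where $\ell(t)=\frac12\int_0^tb^2$ and $\gamma=-b'/(2b)$. Then $w(t)\in H^2\cap H_0^1(\Omega)$ and $\|w(t)\|_2=1+o(1)$. We claim that
\begin{equation}\label{quasi}
\|(\partial_t^2-\Delta)w(t)\|_2\lesssim K^6=\lambda/K.
\end{equation}
By \eqref{weights}, the terms where $\zeta$ is differentiated are negligible. Next, $\Delta$ differs from $\partial_x^2+(1+b(t)^3x)\partial_s^2$ by
\[O(x^2+x|s-t|)\partial_s^2+O(1)\partial_x+O(x)\partial_s,\]
which contributes $O(K^6)$.

After removing the factor $b^{1/2}$, the derivatives act on $W$ as $\partial_s=\partial_Y$, $\partial_x=b\partial_X+2\gamma x\partial_Y$ and $\partial_t=-\partial_Y+\mathcal D$, where
\[\mathcal D=\ell'\partial_\ell+\frac{b'}bX\partial_X+\frac{b'}{2b}+\gamma'x^2\partial_Y.\]
The terms $\mathcal D^2$ and $x^2\partial_Y^2$ contribute $O(K^6)$. What remains is
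\[-2\ell'\partial_Y\partial_\ell-b^2(\partial_X^2+X\partial_Y^2)-\Big(\frac{b'}b+2\gamma\Big)(2X\partial_X+1)\partial_Y.\]
This annihilates $W$, by \eqref{model} and the choice of $\ell$ and $\gamma$. So \eqref{quasi} holds.

Since $\lambda\leq\eta\leq(1+\delta)\lambda$, we also have
\[\lambda^{-1}\|(i\partial_t-\lambda)w\|_2+\lambda^{-2}\|(P^2-\lambda^2)w\|_2\leq C\delta+o(1).\]
Take $\beta$ equal to $1$ near $1$. By the spectral theorem, both $\beta(P/\lambda)w$ and $w_+=(P+i\partial_t)w/(2\lambda)$ are within $C\delta+o(1)$ of $w$ in $L^2$. By \eqref{quasi}, $(i\partial_t-P)w_+=O(1/K)$ in $L^2$. Hence, for $|t|,|t_1|\leq T_0$,
\begin{equation}\label{follow}
\|e^{i(t_1-t)P}\beta(P/\lambda)w(t_1)-w(t)\|_2\leq C\delta+o(1).
\end{equation}

\emph{Step 3: concentration near $t=0$.} Sturm comparison gives $e_k(X)\geq X/2$ for $0\leq X\leq c\,\omega_k^{-1/2}$. Suppose that $|\ell|\leq cK^{-3}$, $|Y|\leq(10\delta\lambda)^{-1}$ and $0\leq X\leq cK^{-5}$, with $c$ small. Then all the phases in $e^{-i\lambda Y}W$ are at most $1/5$ in absolute value, and so $|W|\geq c(\delta K\lambda^3)^{1/2}X$. The integral of $|W|^2$ over this box is bounded below independently of $\delta$ and $K$, because $K\lambda^2=K^{15}$. Thus, for $|t|\leq cK^{-3}$, there is a set $E_t\subset\Omega$ such that
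\begin{equation}\label{focus}
|E_t|\lesssim K^{-12},\qquad\|w(t)\|_{L^2(E_t)}\geq c_0>0.
\end{equation}

\emph{Step 4: spreading at a later time.} Let $I=[\ell(T_0)/2,\ell(T_0)]$ and $\ell\in I$, and write $Y=\ell v$. In the variable $\tau=\eta/\lambda$,
\[W_k=(\lambda/K)^{1/2}\int e^{i\ell(\lambda v\tau-\omega_k\lambda^{1/3}\tau^{1/3})}\mathcal B_k(\tau,X)\,d\tau,\qquad\|\partial_\tau^j\mathcal B_k\|_{L^2_X}\lesssim K^j.\]
For $|v|\geq Ca$, integration by parts shows that $W_k$ is negligible in $L^2$. For $|v|\leq Ca$, the phase is $K^3$ times a function that is bounded in $C^\infty$ and has second derivative $\gtrsim1$. Its only critical point is $\eta_k=(\omega_k/3v)^{3/2}$, for $v>0$, and the critical value is $-\pi\ell\kappa_k/\sqrt{3v}$.

Apply stationary phase with three terms \cite[Theorem 7.7.5]{Ho}, after pairing with a unit vector of $L^2_X$. The leading term is
\[W_k^\sharp=\ell^{-1/2}b_k(v,X)e^{-i\pi\ell\kappa_k/\sqrt{3v}},\qquad|b_k|\lesssim(Ka)^{-1/2}\lambda^{1/3}|e_k(\eta_k^{2/3}X)|.\]
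Here $b_k$ does not depend on $\ell$, and it is supported where $\eta_k\simeq\lambda$, so where $v\simeq a$. Each further term gains $K^2/K^3$, and the remainder in the integral is $O(K^{-9}K^6)$. Hence $\|W_k-W_k^\sharp\|_2\lesssim K^{-3/2}$. With $W^\sharp=\sum W_k^\sharp$, this gives
\[\|W(\ell)-W^\sharp(\ell)\|_2\lesssim K^{-1/2}.\]

We have $|\mathrm{Ai}(z)|\lesssim(1+|z|)^{-1/4}$, with exponential decay for $z>0$, and $|\mathrm{Ai}'(-\omega_k)|\simeq\omega_k^{1/4}$. So $\|e_k\|_4^4\lesssim\omega_k^{-1}\log K$, and
\[\iint|b_k|^4\,dv\,dX\lesssim(Ka)^{-2}\log K.\]
As $v^{-1/2}\simeq K^2$, Lemma \ref{count} applies for each fixed $(v,X)$. It yields
\[\int_I\|W^\sharp(\ell)\|_4^4\,d\ell\lesssim K\log K\cdot K\cdot(Ka)^{-2}\log K=K^8\log^2K.\]
Choose $t_1\in(0,T_0]$, with $\ell(t_1)\in I$, at which $\|W^\sharp(\ell(t_1))\|_4^4\lesssim K^8\log^2K$. The part of $W^\sharp(\ell(t_1))$ where its modulus exceeds $K^4\log^2K$ is $o(1)$ in $L^2$, by Chebyshev's inequality. Remove this part, and use what is left in place of $W$ in the formula for $w(t_1)$. We obtain $f$ with
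\[\|f-w(t_1)\|_2=o(1),\qquad\|f\|_p\leq\|f\|_2^{2/p}\|f\|_\infty^{1-2/p}\lesssim K^{4-8/p}\log^2K.\]

\emph{Step 5: conclusion.} Fix $\delta$ so that $C\delta<c_0/4$ in \eqref{follow}. For large $K$ and $|t|\leq cK^{-3}$, \eqref{follow} and \eqref{focus} show that $e^{i(t_1-t)P}\beta(P/\lambda)f$ has norm at least $c_0/2$ in $L^2(E_t)$. By H\"older's inequality,
\[\|e^{itP}\beta(P/\lambda)f\|_{L^p([0,T]\times\Omega)}\gtrsim K^{12(\frac12-\frac1p)}K^{-\frac3p}=K^{6-\frac{15}p}.\]
Dividing by $\|f\|_p$, we see that the constant in \eqref{LS} is at least of order $K^{2-7/p}\log^{-2}K$. Since $K^{2-7/p}=\lambda^{2/7-1/p}$, the theorem follows.\qed

\section{Estimate of the kernels}\label{seckernel}

We prove parts ii and iii of Proposition \ref{layers}. Let $\mathcal K_t(x,x')$ be the kernel of $e^{itP}\psi(P,D_\theta)$, for $0\leq t\leq T$. We must bound $\|\mathcal K_t(x,\cdot)\|_1$ uniformly in $x$. We bound its $L^2$ norm and the area of the set outside which it is negligible, and then use the Cauchy--Schwarz inequality.

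\subsection{The $L^2$ norm}

We claim that
\begin{equation}\label{L2}
\|\mathcal K_t(x,\cdot)\|_2^2\lessapprox\lambda^2/M.
\end{equation}
If $M\leq L$, this follows from the bound $O(\lambda^2)$ for the spectral function, a consequence of the domination of the Dirichlet heat kernel by the free one.

If $M\geq L$, we may assume $r\geq1/2$ by Lemma \ref{bessel}.iii. Fix $n$, and let $G(r)$ be a combination of the $J_n(\lambda_{n,k}r)$ in the layer, of norm one in $L^2(r\,dr)$. The energy identity and $r\leq1$ give $\|G'\|^2\leq\max_k(\lambda_{n,k}^2-n^2)\lesssim Q^2$. Since $G(1)=0$, it follows that $|G(r)|^2\lesssim Q$. By duality, the squares of the normalized eigenfunctions with this $n$ add up to $O(Q)$ at $x$. Summing over $n$ gives $\lambda Q=\lambda^2/M$.

\subsection{The essential support}

By \eqref{poisson},
\[\mathcal K_t(x,x')=\frac1{2\pi}\sum_{j,n}\int e^{i(t\rho+n(\theta-\theta')+2\pi j\Theta)}J_n(\rho r)J_n(\rho r')\psi\,\rho\,d\rho.\]
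The terms with $|j|\geq LM$ are negligible, by integration by parts in $\rho$ as in the proof of Proposition \ref{transplant}.

Insert \eqref{Jn} for both Bessel functions, as an integral over $\R$ with a smooth cutoff $\chi(\alpha)$. If $M\geq L$ we take the cutoff of Lemma \ref{bessel}.iii. Otherwise we take one whose $2\pi$-translates add up to $1$. In both cases $|\alpha|\lesssim L/M$ on its support. Now apply Poisson summation in $n$, with dual index $l$. Since $|j\partial_n\Theta|\lesssim L$, the terms with $|l|\geq L^2$ are negligible. We are left with $\lessapprox M$ integrals
\begin{equation}\label{Ijl}
\int e^{i\rho\Psi}e^{2\pi ijg}\psi\,\chi(\alpha)\chi(\alpha')\rho^2\,d\rho\,d\nu\,d\alpha\,d\alpha',
\end{equation}
where
\[\Psi=t+2j\phi_1(\nu)+\nu(\theta-\theta'+2\pi l)+(\nu\alpha-r\sin\alpha)-(\nu\alpha'-r'\sin\alpha').\]

\emph{Proof of ii.} If $M\leq L$, then $\lambda\lessapprox K$ and \eqref{L2} suffices. If $M\geq L$, we may assume $r,r'\geq1-La$. Then $\Psi=t+\theta-\theta'+2\pi l+O(L^3a)$. At fixed $\nu$, each $\rho$ derivative of the amplitude costs $O(LM/\lambda)=O(La)$. So \eqref{Ijl} is negligible unless $|t+\theta-\theta'+2\pi l|\lesssim L^3a$. This confines $x'$ to a set of area $\lessapprox a^2$. With \eqref{L2} we get $A_\infty^2\lessapprox a^2\lambda^2/M=K^2M$.

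\emph{Proof of iii.} Let $K\geq M^2$, so that $|j|K^{-1/2}\leq L$. We use a decomposition in the style of \cite{SSS}. In the variables $\vartheta=\theta+\alpha$ and $\vartheta'=\theta'+\alpha'$,
\[\Psi=t+2j\phi_1(\nu)+\nu(\vartheta-\vartheta'+2\pi l)-x\cdot\mathbf e(\vartheta)+x'\cdot\mathbf e(\vartheta'),\qquad\mathbf e(\vartheta)=(\sin\vartheta,-\cos\vartheta).\]
Cut the variables $(\nu,\vartheta,\vartheta')$ smoothly, and independently of $x'$, into cells with sides $h_1,h_2,h_2$, where
\[h_1=a(KM)^{-1/2},\qquad h_2=M^{-1}K^{-1/2}.\]
These satisfy
\[\lambda h_1^2\,|j\phi_1''|\lesssim L,\qquad\lambda h_1h_2=M^{-1/2},\qquad\lambda h_2^2\,(|\alpha|+|\alpha'|)\lesssim L,\qquad\lambda h_2^3=K^{-1/2}.\]
After rescaling a cell to unit size, the derivatives of $\lambda\Psi$ of order at least two are therefore $O(L)$. Each derivative of the amplitude, in these variables or in $\rho/\lambda$, costs $O(L)$. Integrating by parts, we see that a cell is negligible unless, at its center, $|\vartheta-\theta|\lesssim L/M$ and
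\[\lambda h_2|\partial_\vartheta\Psi|+\lambda h_1|\partial_\nu\Psi|+\lambda h_2|\partial_{\vartheta'}\Psi|+\lambda|\Psi|\lesssim L^2.\]

Fix $x,t,j,l$. There are $\lessapprox K^{1/2}$ choices of $\vartheta$. The condition on $\partial_\vartheta\Psi=\nu-r\cos(\vartheta-\theta)$ then leaves $\lessapprox(\lambda h_1h_2)^{-1}=M^{1/2}$ choices of $\nu$. The condition on $\partial_\nu\Psi=2j\phi_1'(\nu)+\vartheta-\vartheta'+2\pi l$ leaves $\lessapprox M^{1/2}$ choices of $\vartheta'$. The last two conditions confine $x'$ to a rectangle of area $\lessapprox(\lambda^2h_2)^{-1}$. Summing over $j$ and $l$, the total area is
\[\lessapprox M\cdot K^{1/2}M\cdot(\lambda^2h_2)^{-1}=\lambda^{-1}.\]
With \eqref{L2} this gives $A_\infty^2\lessapprox\lambda$, and completes the proof of Proposition \ref{layers}.\qed

\appendix

\section{Estimates of Bessel functions: proof of Lemma \ref{bessel}}\label{appB}

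\subsection{The Hankel function}

Let $n=x\cos\gamma$ and $q=x\sin\gamma$, with $0<\gamma<\pi$. In the integral $H_n(x)=\frac1{\pi i}\int_{-\infty}^{\infty+\pi i}e^{x\sinh t-nt}dt$ of \cite[(10.9.18)]{DLMF}, put $t=i\gamma+w$. This gives
\[H_n(x)=e^{i(q-n\gamma)}F(q,n),\qquad F(q,n)=\frac1{\pi i}\int_\Gamma e^{iq(\cosh w-1)+n(\sinh w-w)}dw.\]
We may take for $\Gamma$ the curve $w=u+i\,\mathrm{sgn}(u)\arccos(u/\sinh u)$, $u\in\R$, whose ends lie in the correct valleys for every $\gamma$.

On $\Gamma$, the quantity $\sinh w-w$ is purely imaginary, and $\mathrm{Re}\,(i(\cosh w-1))=-d(u)$, where $d(u)=(\sinh^2u-u^2)^{1/2}$. Also $|\cosh w-1|\lesssim d$ and $|\sinh w-w|\lesssim d^{3/2}$. Hence, for $q\geq1$,
\[|\partial_q^j\partial_n^lF|\lesssim\int d^{\,j+3l/2}e^{-qd}du\lesssim q^{-1/2-j-3l/2}.\]

Take $x=\rho r$ with $1\leq r\leq1+a$. Then $q-n\gamma=S_r$. The ratio $q/Q\simeq1$ is a symbol, smooth in $(r-1)/a$, and $n/\lambda$ is a symbol. Since $\lambda Q^{-3/2}=K^{-1/2}\lesssim1$, part i follows.

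The same bound shows that $Q^{1/2}(F(q,n)-F(q,0))$ is $K^{-1/2}$ times a symbol. Moreover $F(q,0)=e^{-iq}H_0(q)=(2/\pi q)^{1/2}e^{-i\pi/4}(1+O(1/q))$, and this can be differentiated. Thus
\begin{equation}\label{h1}
h_1=(2Q/\pi q)^{1/2}e^{-i\pi/4}+K^{-1/2}\times(\text{a symbol}).
\end{equation}

\subsection{The phase and the zeros}

The Wronskian relation is $\mathrm{Im}(\overline{H_n}H_n')=2/(\pi\rho)$, and part i gives $|H_n'(\rho)|\lesssim Q^{-1/2}M^{-1}$. Hence $|h_1|\gtrsim1$, also when $K\simeq1$. Put
\[\Theta=\frac12+\frac1\pi\arg H_n(\rho),\qquad\text{so that}\qquad g=\frac12+\frac1\pi\arg h_1.\]
By \eqref{h1}, the derivatives of $g$ are $O(K^{-1/2})$. The Wronskian gives $\partial_\rho\Theta=2/(\pi^2\rho|H_n|^2)\simeq1/M$.

Since $J_n=|H_n|\sin\pi\Theta$, the zeros of $J_n$ are the points where $\Theta\in\Z$. At such a point,
\[\int_0^1J_n(\rho r)^2r\,dr=\tfrac12J_n'(\rho)^2=\tfrac12\pi^2|H_n|^2(\partial_\rho\Theta)^2=\partial_\rho\Theta/\rho.\]

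If $a>1/32$, then $K\simeq\lambda$. By \eqref{h1} we may choose the argument so that $g=\frac14+O(\lambda^{-1/2})$. Then $S_1(\lambda_{n,k},n)=\pi\kappa_k+O(\lambda^{-1/2})$ by \eqref{airy}, and $\partial_\rho S_1\simeq1$. This gives \eqref{zeros}.

If $a\leq1/32$, then $n\simeq\lambda$. We choose the standard argument, for which $\lambda_{n,k}$ is the $k$th positive zero of $J_n$. Olver's expansion \cite{Ol}, \cite[\S10.21(viii)]{DLMF} states that, uniformly in $k$ as long as $z$ stays bounded,
\[\lambda_{n,k}=nz+O(1/n),\qquad\text{where}\quad n\big(\sqrt{z^2-1}-\operatorname{arcsec}z\big)=\tfrac23\omega_k^{3/2}.\]
The last equation says that $nz=\Lambda(n,\kappa_k)$. In both cases $k\simeq S_1\simeq K$. This proves part ii.

\subsection{Derivatives and localization}

The derivative bound in part iii is immediate from \eqref{Jn} if $M\lesssim1$. Otherwise $n\simeq\lambda$ and $x=\rho r\leq n+C\lambda a$. Let $C'$ be large. Where $|\alpha|\simeq\gamma\geq C'/M$, the phase of \eqref{Jn} has derivative $n-x\cos\alpha\gtrsim\lambda\gamma^2$. Its second derivative is $O(\lambda\gamma)$, and the higher ones are $O(\lambda)$. So a smooth piece of the integral on this set contributes $O(\gamma^{l+1}(\lambda\gamma^3)^{-N})$ to $J_n^{(l)}(x)$.

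We have $\lambda\gamma^3=K(M\gamma)^3\gtrsim(M\gamma)^3$. Summing over dyadic $\gamma$, and bounding the part $|\alpha|\lesssim1/M$ trivially, gives the derivative bound. The same estimate shows that the part $|\alpha|\geq L/M$ is negligible.

Finally, if $r\leq1-La$, then $n-x\cos\alpha\gtrsim\lambda La$ everywhere. The estimate then applies also to the central piece $|\alpha|\lesssim\gamma=(La)^{1/2}$, and $J_n(x)$ is negligible.\qed

\section{Uniformity in the local smoothing estimate: proof of Lemma \ref{unif}}\label{appU}

The theorem of \cite{GLMX} states that a Fourier integral operator
\[G\mapsto\int e^{i\varphi(X,\tau,\xi)}b(X,\tau,\xi)\hat G(\xi)\,d\xi,\]
with $b$ of negative order and compactly supported in $(X,\tau)$, maps $L^4(\R^2)$ to $L^4(\R^3)$ if $\varphi$ satisfies the cinematic curvature condition of \cite{So91}. For $\varphi=X\cdot\xi+\xi_1\Phi(\tau,\xi_2/\xi_1)$, that condition is $\partial_\tau\partial_z^2\Phi\neq0$. The kernel of $\mathcal M_\tau(D)$ decays rapidly outside a fixed ball, so the estimate can be summed over unit squares. This proves the lemma for any one fixed phase. We deduce the uniformity by placing a sequence of phases inside a single one.

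Suppose that the lemma fails for some $\eps\in(0,1)$. The norms are bounded by a power of $1+R$. So there are admissible data $\Phi_j,\chi_{2,j}$ and $R_j\to\infty$ for which the norm exceeds $R_j^\eps$. Put $\delta_j=R_j^{-\eps/4}$. Passing to a subsequence, we may assume $\delta_j\leq2^{-j^2}$.

Cut the support of $\chi_{2,j}$ smoothly into $O(1/\delta_j)$ intervals of length $\delta_j$. One piece, centered at $z_j$, has norm $\gtrsim R_j^{3\eps/4}$. Subtracting from $\Phi_j$ a function affine in $z$ only translates the output. The linear change $\xi\mapsto(\delta_j^2\xi_1,\delta_j(\xi_2-z_j\xi_1))$ then replaces $R_j$ by $R_j\delta_j^2$, and replaces the phase by
\[c_j(\tau)z^2+\delta_jE_j(\tau,z),\qquad|z|\leq2.\]
Here $c_j$ and $E_j$ are bounded in $C^\infty$, and $|c_j'|\gtrsim1$. The new cutoff is supported in $|z|\leq1$. Use $c_j(\tau)$ as the new variable $\tau$. It ranges in a fixed compact interval $I_*$, and we extend $E_j$ to a neighborhood of $I_*$ with uniform bounds.

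Let $\zeta\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. For $j_0$ large, define
\[\Phi_*(\tau,z)=\tau z^2+\sum_{j\geq j_0}16^{-j}\delta_j\,(\zeta E_j)\big(\tau,4^j(z-2^{-j})\big).\]
The terms of the sum have disjoint supports, and the sum converges in $C^\infty$ because $\delta_j\leq2^{-j^2}$. Moreover $\partial_\tau\partial_z^2\Phi_*\geq1$. So the estimate holds for $\Phi_*$, with the exponent $\eps/2$.

On $|z-2^{-j}|\leq4^{-j}$, the phase $\Phi_*$ is a rescaled copy of $\tau z^2+\delta_jE_j$, up to a function affine in $z$. Smooth cutoffs to such sectors, at a dyadic frequency, are uniformly bounded on $L^4$. Hence the piece selected above has norm
\[\lesssim(16^jR_j\delta_j^2)^{\eps/2}\lesssim R_j^{\eps/2}.\]
This contradicts the lower bound $R_j^{3\eps/4}$ as $j\to\infty$.\qed

\begin{thebibliography}{GLMX}
\bibitem[BB]{BB} V.~M. Babich, V.~S. Buldyrev, \emph{Short-Wavelength Diffraction Theory}, Springer, 1991.
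\bibitem[BHS]{BHS} D. Beltran, J. Hickman, C.~D. Sogge, Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds, \emph{Anal. PDE} 13 (2020).
\bibitem[BD]{BD} J. Bourgain, C. Demeter, The proof of the $l^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015).
\bibitem[Ch]{Ch} A. Chabert, $L^4$ norm of spectral projectors on polynomially small frequency intervals for $S^1$-symmetric surfaces, arXiv:2605.30679.
\bibitem[dL]{dL} K. de Leeuw, On $L_p$ multipliers, \emph{Ann. of Math.} 81 (1965).
\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapters 9 and 10.
\bibitem[GLMX]{GLMX} C. Gao, B. Liu, C. Miao, Y. Xi, Square function estimates and local smoothing for Fourier integral operators, \emph{Proc. London Math. Soc.} 126 (2023).
\bibitem[GWZ]{GWZ} L. Guth, H. Wang, R. Zhang, A sharp square function estimate for the cone in $\R^3$, \emph{Ann. of Math.} 192 (2020).
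\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem[Iv]{Iv} O. Ivanovici, Counterexamples to the Strichartz inequalities for the wave equation in general domains with boundary, \emph{J. Eur. Math. Soc.} 14 (2012).
\bibitem[ILP14]{ILP14} O. Ivanovici, G. Lebeau, F. Planchon, Dispersion for the wave equation inside strictly convex domains I: the Friedlander model case, \emph{Ann. of Math.} 180 (2014).
\bibitem[ILP21]{ILP21} O. Ivanovici, G. Lebeau, F. Planchon, Strichartz estimates for the wave equation on a 2D model convex domain, \emph{J. Differential Equations} 300 (2021).
\bibitem[MSS]{MSS} G. Mockenhaupt, A. Seeger, C.~D. Sogge, Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates, \emph{J. Amer. Math. Soc.} 6 (1993).
\bibitem[Ol]{Ol} F.~W.~J. Olver, The asymptotic expansion of Bessel functions of large order, \emph{Philos. Trans. Roy. Soc. London A} 247 (1954).
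\bibitem[OA]{OA} OpenAI, Critical local smoothing for the three-dimensional wave equation, preprint (2026), github.com/openai/math.
\bibitem[SSS]{SSS} A. Seeger, C.~D. Sogge, E.~M. Stein, Regularity properties of Fourier integral operators, \emph{Ann. of Math.} 134 (1991).
\bibitem[SS94]{SS94} H.~F. Smith, C.~D. Sogge, $L^p$ regularity for the wave equation with strictly convex obstacles, \emph{Duke Math. J.} 73 (1994).
\bibitem[SS07]{SS07} H.~F. Smith, C.~D. Sogge, On the $L^p$ norm of spectral clusters for compact manifolds with boundary, \emph{Acta Math.} 198 (2007).
\bibitem[So91]{So91} C.~D. Sogge, Propagation of singularities and maximal functions in the plane, \emph{Invent. Math.} 104 (1991).
\bibitem[Wo]{Wo} T. Wolff, Local smoothing type estimates on $L^p$ for large $p$, \emph{Geom. Funct. Anal.} 10 (2000).
\end{thebibliography}

\end{document}
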